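\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\In}{{\rm in}}
\newcommand{\Out}{{\rm out}}

\begin{document}
\title{Scattering Data Determine the Wedge Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent An asymptotically complete local quantum field theory of a massive scalar particle in four dimensions, with non--trivial two--particle scattering, is shown to be fixed by its S--matrix. Two such theories with the same S--matrix have the same wedge algebras, and hence the same maximal net of local observables. No crossing relation for formfactors, no phase space condition and no hypothesis on particle production is needed. The proof constructs bounded wedge--localized operators from the incoming and outgoing fields of very fast particles.
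\end{abstract}

\section{Introduction}

The algebraic approach to inverse scattering, proposed by Schroer \cite{Sch1}, has two steps. One passes from the S--matrix to the algebras of wedge regions, and then obtains the local observables as their intersections. Buchholz and Lechner \cite{BuLe} reduced the second step, in two dimensions, to a nuclearity property of the modular operator. This led to the construction of many theories with factorizing S--matrix \cite{Le,AlLe}.

In physical spacetime even the first step has been missing. The temperate polarization--free generators used in two dimensions are incompatible with interaction there \cite{BoBuSch}. The scattering data do fix the modular operator and conjugation of a wedge \cite{Mu}, but these do not fix the algebra. So it has remained open whether the S--matrix contains the local theory at all.

The question is an old one. Borchers \cite{Bo} showed that relatively local fields have the same S--matrix, and one asks for the converse. Buchholz and Fredenhagen \cite{BuFr} obtained it for a non--interacting massless particle. Schroer \cite{Sch2} gave an argument for massive theories, taking as a hypothesis the crossing property of all multi--particle formfactors of wedge--localized operators.

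In this article the converse is proved for interacting theories of one massive scalar particle, from the standard assumptions alone. The argument has three parts. First, wedge operators which create a very fast particle act on slower states as asymptotic fields do: outgoing fields for right movers, incoming fields for left movers. Secondly, a product of four such operators changes the velocity of a slow particle by two elastic collisions. Repeating this brings a fast particle to rest inside the wedge. Thirdly, the resulting creation operator can be made uniformly bounded. It can then be fed back into the construction, which removes the errors of the first part.

Several tools come from elsewhere. Lemma \ref{transverse} adapts the proof of the chaos bound \cite{MaShSt,HaKuTa}. Products of asymptotic fields in mixed time order are studied in \cite{CGHM}. The factorization of double scattering at fixed energies goes back to \cite{He2}. The normalization in Section 6 is amplitude amplification \cite{BHMT,GSLW}.

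Section 2 states the assumptions and the result, and Section 3 contains estimates from modular theory. The three parts of the argument occupy Sections 4 to 6. Some remarks conclude the article.

\section{Setting and main result}

We choose the particle mass as unit and assume the following.\\[1mm]
(a) $\cA$ is a local net of von Neumann algebras on the double cones of ${\mathbb R}^4$, acting on $\cH$. It is covariant under a continuous unitary representation $U$ of the proper orthochronous Poincar\'e group satisfying the spectrum condition. There is a unique vacuum $\Omega$, cyclic for each local algebra.\\[1mm]
(b) The mass spectrum is $\{0\}\cup\{1\}\cup[2,\infty)$, and $U$ is irreducible of spin zero on the subspace $\cH_1$ of mass $1$. The Haag--Ruelle wave operators $V^\In,V^\Out$ map the Bose Fock space of such a particle onto $\cH$.\\[1mm]
(c) The S--matrix $S\doteq V^{\Out\,*}V^\In$ is not the identity on the two--particle space.\\[1mm]
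\indent The algebra of a wedge is generated by the local algebras it contains.

\begin{theorem}\label{main}
Let $\cA_1,\cA_2$ satisfy (a), (b), (c) and have the same S--matrix. Then the unitary $V\doteq V_2^\In V_1^{\In\,*}$ satisfies
\begin{equation}
V\cA_1(W)V^*=\cA_2(W)\quad\text{for every wedge }W.
\end{equation}
So the two nets are relatively local after this identification, and their dual nets ${\cal O}\mapsto\bigcap_{W\supset{\cal O}}\cA_i(W)$ coincide.
\end{theorem}

Condition (c) cannot be dropped from this statement. For the free field, multiplying both wave operators by $e^{i\varphi N}$, with $N$ the particle number, preserves $S$ but in general changes the wedge algebras.

We write $x^\pm=x_1\pm x_0$ for points and $k^\pm=k_0\pm k_1$ for momenta. Thus $kx=\frac12(k^-x^+-k^+x^-)-k_\perp x_\perp$, and a displacement by $k$ changes $(x^+,x^-)$ by $(k^+,-k^-)$. The rapidity is $\theta=\frac12\log(k^+/k^-)$. Let $W=\{x^\pm>0\}$, $\cM=\cA(W)$, $\alpha_g={\rm Ad}\,U(g)$, and $\cM(a)=\alpha_a(\cM)$ for $a=(a^+,a^-)$. Boosts are those in the $1$--direction, $e^{itK}$. Their adjoint action about $a$ is $\beta^a_t$, and $\beta_t=\beta_t^0$. The vacuum state is $\omega$.

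Besides Haag--Ruelle theory we use two known consequences of (a) and (b). The first is the Bisognano--Wichmann property \cite{Mu}. The modular operator of $(\cM,\Omega)$ is $\Delta=e^{-2\pi K}$, the modular conjugation $J$ extends $U$ by the reflection about the edge of $W$, and $\cM'=\cA(-W)$.

The second concerns the elastic amplitude. Write the connected two--particle kernel of $S$ as $i\delta^4(k_1+k_2-k_3-k_4)F(\nu,t)$, with $\nu=2k_1k_2$ and $t=(k_1-k_3)^2$. Fixed--$t$ dispersion relations \cite{He1} hold with finitely many subtractions in the present setting \cite{EpGlMa}, and extend to a disc in $t$ \cite{Ma}. In particular there are $t_0,\nu_0,N>0$ such that $F$ is the distributional boundary value of a function holomorphic in
\begin{equation}\label{martin}
|t|<t_0,\quad|\nu|>\nu_0,\quad0<\arg\nu<3\pi/4,
\end{equation}
and bounded there by $C(|\nu|+1/{\rm Im}\,\nu)^N$. Moreover,
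\begin{equation}\label{forward}
F(\nu,0)=f_0(\nu^2)+\nu^{2N}\int_4^\infty\frac{d\mu(x)}{x-\nu^2}.
\end{equation}
Here $f_0$ is a real rational function with poles in $[0,4]$, and $\mu$ is a finite positive measure. By (c) and the optical theorem, $\mu((4,\infty))>0$.

Our constructions depend on a large parameter $D$. A quantity is \emph{moderate} if it is bounded by $\exp(C\log^CD)$. It is \emph{negligible} if it is $O(\exp(-D^\alpha))$ for some $\alpha>0$, and $\approx$ denotes equality up to a negligible error in norm. All bounds are uniform in the data which vary with $D$, and the exponents $\alpha$ that occur are absolute constants. A \emph{superposition} is an integral against a measure of moderate total variation.

A function is \emph{Gevrey at scale $s$} if its derivatives of order $n$ are bounded by $(Cs)^nn!^2$ times a moderate factor. If no scale is named, it is $1$. We shall often use non--stationary phase in the following form. Let $f$ be Gevrey at scale $s$ with bounded support, and let $\phi$ be real analytic with uniform bounds and $|\nabla\phi|\geq c$. Then $|\int fe^{i\lambda\phi}|$ is at most $\exp(-c\sqrt{\lambda/s})$ times a moderate factor. We fix an even Gevrey function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and write $\chi(k)=\int\check\chi(t)e^{itk}dt$.

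Each statement below has reflected versions, with the same proof. Time reflection exchanges the indices $\pm$ and the labels in and out. Space reflection exchanges right and left.

\section{Modular estimates and their consequences}

The first lemma shows how states can be created from the left, and what this implies far to the right. Its part (ii) is a form of the cluster theorem \cite{Fr}.

\begin{lemma}\label{basic}
(i) If $T\in\cM(a)$ has Arveson spectrum in $[-\lambda,\lambda]$ under $\beta^a$, then $T\Omega=T'\Omega$ with $T'\in\cM(a)'$ and $\|T'\|\le e^{\pi\lambda}\|T\|$.\\[1mm]
(ii) If $Y'\in\cM(a)'$ and $Z\in\cM(a+r)$ with $r^\pm>0$, then
\[
\|ZY'\Omega\|^2\le\|Z\Omega\|^2\|Y'\Omega\|^2+e^{-\sqrt{r^+r^-}}\|Z\|^2\|Y'\|^2 .
\]
(iii) If $Y'\in\cM(a)'$, $Q>0$ and $h\ge1$, there is $Y''\in\cM(a-(0,h/Q))'$ with
\[
\|Y''\|\le e^{Ch}\|Y'\|,\qquad\|Y''\Omega-\chi(P^+/Q)Y'\Omega\|\le Ce^{-c\sqrt h}\,\|Y'\Omega\|.
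\]
\end{lemma}

\begin{proof}
Let $a=0$. For (i), take $T'=J\Delta^{1/2}T^*\Delta^{-1/2}J$ and use that $t\mapsto\beta_t(T)$ has exponential type $\lambda$.

For (ii), write $Z^*Z=\alpha_r(Z_0)$. Then
\[
\omega(Y'^*Y'Z^*Z)=\big(\Delta^{-1/4}Y'^*Y'\Omega,\,e^{-(r^+P^-+r^-P^+)/2}\Delta^{1/4}Z_0\Omega\big).
\]
On $\Omega^\perp$ one has $P^+P^-\ge1$, which gives the bound.

For (iii), modify $\chi$ on the negative axis so that its support lies in $[-\frac12,2]$. Put $\varphi(k)=(1+k)^{2-6ih}(k+i)^{-4}$. Both $\varphi$ and $\varphi'$ belong to the Hardy space of the upper half plane, with norms at most $e^{Ch}$. So $\varphi$ is the Fourier transform of a function on $[0,\infty)$ of $L^1$--norm at most $e^{Ch}$. For $k\ge0$, however, $|\varphi(k)|\le C$.

The function $b(k)=\chi(k)e^{-ihk}/\varphi(k)$ has phase $6h\log(1+k)-hk$, whose derivative is at least $h$ on the support. By non--stationary phase it differs uniformly by $Ce^{-c\sqrt h}$ from its positive frequency part $b_+$. Hence
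\[
e^{ihk}\varphi(k)b_+(k)=\int_h^\infty f(x)e^{ikx}dx,\qquad\|f\|_1\le e^{Ch},
\]
approximates $\chi$ on $k\ge0$ with this accuracy. Take $Y''=\int f(x)\alpha_{(0,-2x/Q)}(Y')dx$.
\end{proof}

An operator $T$ has \emph{size $(\kappa,Q^+,Q^-)$ at $a$} if
\[
(t,u,v)\mapsto\alpha_{(u/Q^-,\,v/Q^+)}\beta^a_{t/\kappa}(T)
\]
is Gevrey on the unit cube. Sizes add under products. Moving $a$ by $x$ adds $|x^-|Q^++|x^+|Q^-$ to $\kappa$. Size $s$ means size $(s,s,s)$, and $a=0$ if no point is named.

Let $\partial$ generate a one--parameter automorphism group. Convolution with $\lambda\check\chi(\lambda\,\cdot)$ turns $T$ into an operator $T_\lambda$ with spectrum in $[-2\lambda,2\lambda]$, and the Bohr--Favard inequality gives
\begin{equation}\label{favard}
\|T_\lambda\|\le C\|T\|,\qquad\|T-T_\lambda\|\le C\lambda^{-n}\|\partial^nT\|.
\end{equation}

We write $\Phi\in\cC(a;\kappa,Q^+,Q^-)$ if $\Phi$ has moderate norm, has spectral support in $P^\pm\le Q^\pm$ up to a negligible error, and
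\[
\Phi\approx Y'\Omega\quad\text{for some }Y'\in\cM(a)'\text{ with }\|Y'\|\le e^\kappa .
\]
The class grows as $a$ moves into $W$. We abbreviate $\cC(s)=\cC(0;s,s,s)$. If $T\in\cM(a)$ has size $(\kappa_1,Q_1^\pm)$ at $a$, with $\kappa_1\geq1$, then
\begin{equation}\label{class}
T\,\cC(a;\kappa,Q^\pm)\subset\cC(a;\kappa+7D\kappa_1,Q^\pm+2DQ_1^\pm).
\end{equation}
Indeed, with $\lambda=D\kappa_1$ one has $T\Phi\approx T_\lambda\Phi\approx T_\lambda Y'\Omega=Y'T_\lambda'\Omega$ by Lemma \ref{basic}(i). The momentum bounds follow from (\ref{favard}). Note that no error is multiplied by $\|Y'\|$.

The next lemma says that operators at a large transverse distance almost commute on the vacuum, even when a boost has made them timelike. Put $\tau_1=D^{1/100}$. An operator is \emph{small at} a point if it is localized within distance $C\tau_1$ of that point and its Poincar\'e orbit about the point is Gevrey at scale $\tau_1$.

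\begin{lemma}\label{transverse}
Let $A,B\in\cM$ be small at points of the edge of $W$ whose distance is at least $D^{4/5}$. If $e^{|t|}$ is moderate and $D$ is large, then
\[
\|[\beta_t(A),B]\Omega\|\le\exp(-D^{1/20}).
\]
\end{lemma}

\begin{proof}
Let the points be $0$ and $b$, and put $\epsilon=\exp(-D^{0.19})$.

We first need clustering uniformly in $t$. Let $G$ generate the null rotations which fix $P^+$ and shift $P_\perp$ in the direction of $b$. On $\Omega^\perp$ the selfadjoint operator $Y=G/P^+$ commutes with the boosts, and with suitable normalization it is shifted by $|b|$ under $U(b)$. If $\xi\perp\Omega$ has a Poincar\'e orbit which is Gevrey at scale $\tau_1$, then
\[
\|Y^n\xi\|\le\|(P^-)^nG^n\xi\|\le(C\tau_1)^{2n}(2n)!^2
\]
up to a moderate factor. So the part of $\xi$ with $|Y|\ge|b|/2$ has norm at most $\exp(-c(|b|/\tau_1^2)^{1/4})$. For two such vectors, therefore, $|(U(b)\xi,e^{itK}\xi')|\le\epsilon$ for all $t$.

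Write $A_t=\beta_t(A)$ and $T^\flat=JT^*J$. On $\cM$ consider the scalar product
\[
\langle T_1,T_2\rangle\doteq(\Delta^{1/4}T_1\Omega,\Delta^{1/4}T_2\Omega)=\omega(T_1^*T_2^\flat).
\]
One has $\langle A_tB,A_tB\rangle=\omega(B^*B^\flat\beta_t(A^*A^\flat))=g_0+O(\epsilon)$, where $g_0=\langle A,A\rangle\langle B,B\rangle$. The same holds for $BA_t$. It also holds for $A_t^*B$ and $BA_t^*$, since $\langle A^*,A^*\rangle=\langle A,A\rangle$.

The function
\[
g(\zeta)=\big(e^{i\bar\zeta K}A\Omega,\,B^*B^\flat e^{i(\zeta+i\pi)K}A\Omega\big)
\]
is bounded and analytic for $-\pi<{\rm Im}\,\zeta<0$. Its boundary values are $\langle BA_t,A_tB\rangle$ and $\langle A_t^*B,BA_t^*\rangle$. Hence $|g|\le g_0+C\epsilon$ in the strip.

For $|t|\le1$ locality gives $g(t)=g_0+O(\epsilon)$. By the two--constants theorem, the positive harmonic function $u=g_0+C\epsilon-{\rm Re}\,g$ is then at most $\epsilon^c$ at $-i\pi/2$. The Poisson formula yields $\int u(t)e^{-|t|}dt\le C\epsilon^c$. Now
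\[
\|\Delta^{1/4}[A_t,B]\Omega\|^2\le2u(t)+C\epsilon,
\]
and the left side is Lipschitz in $t$ with a moderate constant. So it is at most $\epsilon^{c'}$ whenever $e^{|t|}$ is moderate.

Finally split $[A_t,B]\Omega$ at $K=\lambda\doteq D^{0.18}$. The lower part has norm at most $e^{\pi\lambda/2}\epsilon^{c'/2}$. The upper part has norm at most $\exp(-c\sqrt{\lambda/\tau_1})$, because the commutator is Gevrey at scale $\tau_1$ under boosts.
\end{proof}

\section{Fast particles}

Fix $\rho>0$ and a small $\varepsilon>0$, to be restricted in Section 5. Let $\psi_*\in\cH_1$ be a unit vector with Gevrey wave function, constant on the set $|\theta|\le1$, $||k_\perp|-\rho|\le2\varepsilon$, non--zero there, and supported in $|\theta|\le2$, $||k_\perp|-\rho|\le3\varepsilon$.

A \emph{packet} with \emph{focus} $y$ is a vector $\psi=U(y)e^{itK}f$, where $f$ belongs to a fixed bounded set of Gevrey functions with common compact support. The boost $t$ defines its \emph{rest frame}. The packet is \emph{narrow}, with centre $(\theta_0,w)$, if its wave function is $e^{iky}\chi((\theta-\theta_0)/\varepsilon)\chi(|k_\perp-w|/\varepsilon)$.

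We recall the Haag--Ruelle operators. Smearing a local operator with a Gevrey function on the Lorentz group makes its one--particle wave function Gevrey. Using finitely many Lorentz transforms and Gevrey cutoffs in momentum space, one obtains an operator $A_0$ with compact momentum transfer close to the mass shell, such that $A_0\Omega\in\cH_1$ equals $1$ on any prescribed compact set. We take it invariant under rotations about the $1$--axis. In the rest frame of $\psi$ put
\begin{equation}\label{hr}
A_\psi(\tau)=\int d^3x\,f_\tau({\bf x})\,\alpha_{y+(\tau,{\bf x})}(A_0),
\end{equation}
where $f_\tau$ is the Klein--Gordon solution for which $A_\psi(\tau)\Omega=\psi$.

The norm of $A_\psi(\tau)$ grows at most polynomially. Up to an error $C\exp(-c\sqrt{|\tau|})$ it is localized in $y+\tau\Gamma$, with $\Gamma$ a compact subset of the open forward cone. We truncate it smoothly whenever strict localization is needed. In particular $A_\psi^\pm\doteq A_\psi(\pm\tau_1)$ is small at $y$ in the rest frame. On subspaces of bounded energy, $A_\psi(\tau)$ is bounded uniformly in $\tau$ \cite{Bu}. By the Haag--Ruelle theorem \cite{Ar} and (b), it converges there strongly to the creation operator $a^\Out(\psi)^*$ as $\tau\to\infty$, and to $a^\In(\psi)^*$ as $\tau\to-\infty$.

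Let $\Lambda=D^M$, with $M$ a large constant fixed in Section 6, and let $\tau_0=\Lambda^2$. In this and the next section $X$ is a given operator with
\begin{equation}\label{input}
X\in\cM,\quad\|X\|\le C_0,\quad X\text{ has size }(\Lambda^2,1,1),\quad\|X\Omega-U(\Lambda,\Lambda)\psi_*\|\le e^{-D}.
\end{equation}

Narrow packets with $|w|=\rho$ will be given a type: $+$ for right movers, $-$ for left movers. For type $+$ we define, in the rest frame,
\begin{equation}\label{leaf}
X_\psi=c_*\int_{(1,{\bf x}/\tau_0)\in\Gamma}d^3x\,f_{\tau_0}({\bf x})\,\alpha_{y+(\tau_0,{\bf x})-(\Lambda,\Lambda)}(X),\qquad z_\psi=a^\Out(\psi)^*\chi(P^+).
\end{equation}
Here $1/c_*$ is the constant value of $\psi_*$, so that $X_\psi\Omega\approx\psi$. In the rest frame $X_\psi$ lies in $\cM(y+\tau_0(c,-C))$ and has size $(\Lambda^2,1,1)$ at $y$. The operator $z_\psi$ is bounded and has size $1$ at $y$, because the cutoff limits the number of particles with momenta near the support of $\psi$. For type $-$ one uses $-\tau_0$, $a^\In$ and $P^-$. The essential point is that $z_\psi$ depends only on the scattering data.

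Let $\kappa\ge D^3$. A packet of type $+$ is \emph{fast for} $(a,\kappa,Q^+)$ if, after transforming $y$, $a$ and $Q^+$ to its rest frame,
\begin{equation}\label{fast}
y^+\ge a^+,\qquad y^--a^-\ge\kappa^3,\qquad Q^+\le D^{-2}.
\end{equation}

\begin{lemma}\label{fastlemma}
Let $\Phi\in\cC(a;\kappa,Q^+,\infty)$.\\[1mm]
(i) If $\psi$ is fast for $(a,\kappa,Q^+)$, then $X_\psi\Phi\approx A^+_\psi\Phi\approx z_\psi\Phi$.\\[1mm]
(ii) Let $T$ be a superposition of operators $X_\psi^*Y$. Here the $Y\in\cM(a)$ have moderate norm, and the $\psi$ are fast for $(a,\kappa,Q^+)$, with rapidities differing by $O(1)$. Let $\hat T$ be the corresponding superposition of the $z_\psi^*Y$. If $T$ and $\hat T$ have size $(\kappa/D,Q^+,Q^-)$ at $a$ for some $Q^-$, then $T\Phi\approx\hat T\Phi$.
\end{lemma}

\begin{proof}
Work in the rest frame, with $a=0$ and $d=y^-$. We may replace $\Phi$ by $\chi(DP^+)Y'\Omega$.

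Let $Z=A_\psi(\tau')-A_\psi(\tau)$ with $\tau_1\le\tau\le\tau'\le2\tau$, or let $Z=X_\psi-A_\psi(\tau)$ with $\tau=\tau_0$. Then $Z\Omega=0$ in the first case and $Z\Omega\approx0$ in the second. Up to $Ce^{-c\sqrt\tau}$, the operator $Z$ lies in $\cM(c\tau,d-C\tau)$. Put
\[
\lambda=\kappa+\tau/D,\qquad e=(0,-C_1D\lambda),
\]
with a large constant $C_1$. Errors $e^{-c\sqrt\tau}$ and $e^{-c\sqrt\lambda}$, multiplied by moderate factors and powers of $\tau$, have a negligible sum over dyadic $\tau\ge\tau_1$. We call them summable.

Suppose that, up to a summable error, a vector $\xi$ is created from $\Omega$ by an element of $\cM(e)'$ of norm at most $e^{C\lambda}$. Suppose also that $\|\xi\|$ is bounded by a moderate multiple of a power of $\tau$. Then $Z\xi$ is summably small, by Lemma \ref{basic}(ii), since
\begin{equation}\label{distance}
\sqrt{r^+r^-}\ge c\sqrt{\tau(d+\tau)}\ge c'(\tau+\kappa^{3/2})\gg\lambda.
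\end{equation}
The same holds for $\alpha_g(Z)$ if $g$ consists of a boost of rapidity at most $2$ and a translation along $x^-$ by at most $D\lambda$.

(i) By Lemma \ref{basic}(iii) with $h=C_1\lambda$, this applies to $\xi=\Phi$. So $A_\psi(\tau)\Phi$ converges, and its limit differs negligibly from $A_\psi^+\Phi$ and from $X_\psi\Phi$. Testing with vectors of bounded energy identifies the limit as $z_\psi\Phi$.

(ii) Let ${\cal F}$ be the following average of automorphisms. First multiply the $P^+$--transfer by $\chi(D\,\cdot)$. Then average over boosts with the kernel $\kappa\check\chi(\kappa t)\chi(t)$. By hypothesis ${\cal F}(T)\approx T$ and ${\cal F}(\hat T)\approx\hat T$. So it suffices to compare ${\cal F}(X_\psi^*Y)\Phi$ with ${\cal F}(z_\psi^*Y)\Phi$.

The operator $T_Z={\cal F}(Z^*Y)$ lies in $\cM(e)$ up to a summable error. The generator of $\beta^e$ is the generator of $\beta$ plus $O(D\lambda)$ times that of the $x^-$--translations, and the commutator of the last two is proportional to the translation generator. On $T_Z$ and its derivatives each translation generator costs a factor $C/D$, by Bernstein's inequality. The boost generators fall on the kernel. Hence the $n$--th derivative of $T_Z$ under $\beta^e$ is bounded by
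\[
\big(C(\lambda+n^2)\big)^n\|Z\|\,\|Y\|.
\]
Apply (\ref{favard}) with $n$ of order $\sqrt\lambda$. Up to a summable error, $T_Z$ is then an element of $\cM(e)$ with $\beta^e$--spectrum in $[-C\lambda,C\lambda]$.

By Lemma \ref{basic}(i) and (iii), $\xi=T_Z\Phi$ is therefore a vector of the kind considered above. Now $\|\xi\|^2$ is the ${\cal F}$--average of $(\alpha_g(Z)\xi,\alpha_g(Y)\Phi)$, and the translations larger than $D\lambda$ have summable weight. So $\xi$ is summably small. Consequently ${\cal F}(A_\psi(\tau)^*Y)\Phi$ converges to a vector negligibly close to ${\cal F}(X_\psi^*Y)\Phi$. All these vectors have $P^+\le C/D$. Testing with vectors of bounded energy in this spectral subspace identifies the limit as ${\cal F}(z_\psi^*Y)\Phi$.
\end{proof}

\section{Double scattering}

Interaction enters through a polynomial lower bound on the elastic amplitude. In the forward direction such bounds are due to Jin and Martin \cite{JiMa}, see also \cite{EpMa}. Put $\ell=D^{9/10}$.

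\begin{lemma}\label{lower}
Let $t_*$ lie in a compact subset of $(-t_0,0)$, let $\varepsilon'>0$ be small, and let $p\ge D$ be moderate. There are $p'\in[p,2p]$ and $|u|\le\ell^{1/2}$ such that the function
\[
H_0(\nu,t)=\chi\big((\nu/p'-1)/\varepsilon'\big)\,\chi\big((t-t_*)/\varepsilon'\big)\,e^{iut}
\]
satisfies $|\int H_0F\,d\nu\,dt|\ge p^{-C}$.
\end{lemma}

\begin{proof}
Put $\nu^2=-y$ in (\ref{forward}). Suppose first that $\mu$ has an infinite moment, and let the $n$--th be the first one. Then $F$ is a rational function plus $\pm y^{N-n}I(y)$, where $I(y)=\int x^n(x+y)^{-1}d\mu$. As $I\to0$ and $yI\to\infty$, the two terms cannot cancel.

If all moments are finite, $F$ has an asymptotic expansion in $1/y$. This expansion is not zero, because the moments grow faster than the Laurent coefficients of $f_0$. In both cases the real function $F(iv,0)$ has modulus at least $v^{-C}$ for large $v$, and so has constant sign there.

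Consider $g(\zeta,t)=\int\chi((\sigma-1)/\varepsilon')F(\sigma p\zeta,t)\,d\sigma$ for $\frac14<|\zeta|<4$ in the sector (\ref{martin}). It is bounded by $p^C$, continuous up to the real $\zeta$--axis, and $|g(i,0)|\ge p^{-C}$. Apply the two--constants theorem first in $t$ and then in $\zeta$. This gives $\zeta_1\in[1,2]$ and a real $t_1$ with $|t_1-t_*|\le\varepsilon'$ such that $|g(\zeta_1,t_1)|\ge p^{-C}$. In the Fourier integral of $\chi((t-t_*)/\varepsilon')g(\zeta_1,t)$, the frequencies above $\ell^{1/2}$ are negligible. One of the others gives the assertion.
\end{proof}

Any packet can now be produced by a collision with a fast particle.

\begin{lemma}\label{collision}
Let $\psi$ be a packet with focus $y$, supported in $|\theta|\le3$, $|k_\perp|\le2\rho$. To each $k\in{\rm supp}\,\psi$ let a transverse momentum $w(k)$ be assigned, with $c\le|k_\perp-w(k)|^2\le\min(t_0/2,\rho^2)$. Let $\sigma\in\{0,\ell\}$, let $p\ge D$ be moderate, and let $\varepsilon$ be small. Then
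\begin{equation}\label{coll}
\psi\approx\sum_\alpha c_\alpha\int dx\,h_\alpha(x)\;a^\Out(U(x)R'_\alpha)\,\big(\psi_\alpha\times^\In U(x)R_\alpha\big),
\end{equation}
where $\sum|c_\alpha|$ is moderate and $x$ runs along the $x^-$--axis. To each $\alpha$ belongs a $k\in{\rm supp}\,\psi$ with the following properties.\\[1mm]
(i) $\psi_\alpha$ is narrow. Its centre $\tilde k$ has $\tilde k^-=k^-$ and $\tilde k_\perp=w(k)$.\\[1mm]
(ii) $R_\alpha,R_\alpha'$ are narrow, with rapidities $\log p+O(1)$. Their transverse centres have modulus $\rho$ and difference $k_\perp-w(k)$.\\[1mm]
(iii) The three foci lie within $CD^{1/2}$ of $y-\sigma k$. Those of $R_\alpha$ and $R'_\alpha$ differ by at most $C\tau_1$ in their rest frame.\\[1mm]
(iv) $h_\alpha$ is Gevrey and supported in $|x|\le2D^{1/2}$. Up to a negligible error it restricts the $P^+$--transfer of the pair $R_\alpha,R_\alpha'$ to $k^+-\tilde k^++O(\varepsilon)$.\\[1mm]
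The same holds with the indices $\pm$ exchanged, for left movers $L_\alpha,L_\alpha'$. The data depend on the theory only through $F$.
\end{lemma}

\begin{proof}
Split $\psi$ into pieces of width $\ell^{-1/2}$. Since $kk'=1+O(1/\ell)$ for $k'$ in the piece around $k$, this piece has the form $U(y-\sigma k)\varphi$, with $\varphi$ Gevrey at scale $\ell^{1/2}$. It suffices to treat $\varphi$.

For a test function $H$ of three on--shell momenta consider
\[
\Xi(H)=\int H(k_1,r,r')\,a^\Out(r')\,|k_1,r\rangle^\In .
\]
Put $q=r-r'$ and $k'=k_1+q$, and use the nine coordinates
\begin{equation}\label{coord}
k_1^-,\quad k_{1\perp},\quad q^+,\quad q_\perp,\quad r^+/p,\quad r_\perp .
\end{equation}
In these, $q^-$, $\nu/p$ and $t$ are analytic, also in the parameter $1/p$. At $1/p=0$ they equal $0$, $k_1^-r^+/p$ and $-q_\perp^2$. Hence
\[
k'\in{\mathbb R}^4,\quad\nu/p,\quad t,\quad\arg q_\perp,\quad r_\perp
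\]
are analytic coordinates too, uniformly in $p$, near the configuration described in (i) and (ii). The product of the three mass shell measures has in them a density $j/p$, with $j$ analytic and positive.

Let $H$ be the product of $p/j$, of $\varphi({\bf k}')$, of $H_0(\nu,t)$, and of cutoffs of width $\varepsilon'\ll\varepsilon$ in $k'^2-1$, $\arg q_\perp$ and $r_\perp$. The spectral support of $\Xi(H)$ is close to the mass shell, so $\Xi(H)\in\cH_1$. The disconnected part of $S$ does not contribute, since $r'$ differs from $r$ and from $k_1$. Thus $\Xi(H)$ is $\varphi$ times a fixed non--zero multiple of $\int H_0F$. By Lemma \ref{lower} we may divide by this number.

The function $H$ is unchanged if it is multiplied by the three narrow wave functions, with focus $0$, and by a cutoff of width $\varepsilon$ in $q^+$. Write the last cutoff as an integral over joint translations of $r$ and $r'$, truncated smoothly at $2D^{1/2}$. Expand $H$ itself in a Fourier integral in the coordinates (\ref{coord}). It is Gevrey at scale $1$ in the last three of them, and at scale $\ell^{1/2}=D^{0.45}$ in the others. So the dual variables may be restricted by $\tau_1$ and $D^{1/2}$, respectively. The exponentials translate the packets as stated in (iii). Riemann sums give (\ref{coll}).
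\end{proof}

We combine two such collisions. Let $\psi$ be either $U(D,D)\psi_*$ or a narrow packet with transverse centre of modulus $\rho$. Let $y$ be its focus and $-\log\lambda$ its rapidity, where $c\le\lambda\le\Lambda^{10}$. We work in its rest frame and identify the transverse plane with $\mathbb C$. Fix a small $\delta>0$, and then $\varepsilon\ll\delta$.

For $k\in{\rm supp}\,\psi$ put $\bar k=\rho k_\perp/|k_\perp|$. Apply Lemma \ref{collision} to $\psi$ with right movers and
\[
\sigma=0,\qquad w(k)=(1-\delta+i\delta)\bar k,\qquad p=p_R\doteq\Lambda^{40}\lambda .
\]
Apply it again to each $\psi_\alpha$, with left movers and
\[
\sigma=\ell,\qquad w=\bar k,\qquad p=p_L\doteq\Lambda^{40}/\lambda .
\]
This gives coefficients $c_{\alpha\beta}$ and packets $\psi_{\alpha\beta}$. In the original frame the fast packets have rapidities $\pm40\log\Lambda+O(1)$.

Fix $\alpha,\beta$. Write $s=\psi_{\alpha\beta}$, and write $R,R',L,L'$ for the fast packets, including their translations. Up to $O(D^{1/2})$, the packets $R,R'$ are focused at $y$. The packets $s,L,L'$ are focused at $y_L=y-\ell k''$, for some $k''\in{\rm supp}\,\psi_\alpha$. The \emph{plane} of a right mover is the null plane $x^-={\rm const}$ through its focus, and that of a left mover is $x^+={\rm const}$.

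Since $k''_\perp=(1-\delta+i\delta)\bar k+O(\varepsilon)$ is shorter than $\bar k$ and not parallel to it, one has:\\[1mm]
(G1) $|(y-y_L)_\perp|\ge c\ell$. Moreover $y^+-y_L^+\ge c\ell$ and $y_L^--y^-\ge c\ell$.\\[1mm]
(G2) The lines through $y_L$ with directions in ${\rm supp}\,s$ meet the plane of $R$ at transverse distance at least $c\ell$ from $y$.\\[1mm]
(G3) $|(y-y_L)_\perp\wedge(r-r')_\perp|\ge c\ell$ for $r\in{\rm supp}\,R$ and $r'\in{\rm supp}\,R'$.\\[1mm]
(G4) The centre of $s$ has minus component $k''^-(1+\rho^2)/(1+|k''_\perp|^2)\ge(1+c)k^-$.\\[1mm]
The constant $c$ does not depend on $\varepsilon$. Denoting the two averages over translations by $\int_R$ and $\int_L$, we define
\begin{equation}\label{kick}
\Theta_{\alpha\beta}=\int_R\int_LX_{L'}^*X_{R'}^*X_LX_R,\qquad\hat\Theta_{\alpha\beta}=\int_R\int_Lz_{L'}^*z_{R'}^*z_Lz_R .
\end{equation}

Sizes of such products are found by the following rule. A boost about any point is a boost about the focus followed by a translation. A joint translation of $R$ and $R'$ along $x^-$ can be shifted onto the kernel $h_\alpha$. So an averaged pair has $P^+$--size given by the scale of its kernel, rather than by $p_R$, and this smaller size enters when the reference point is moved. The same holds for $L,L'$. The rule applies equally to the operators $X$, $z$ and $A^\pm$, whatever stands between the members of a pair.

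\begin{proposition}\label{double}
$\sum_{\alpha,\beta}c_\alpha c_{\alpha\beta}\,\hat\Theta_{\alpha\beta}\,\psi_{\alpha\beta}\approx\psi$.
\end{proposition}

\begin{proof}
Fix a compactly supported Gevrey wave function equal to $1$ for $|\theta|\le4$, $|k_\perp|\le2\rho$. Call its translates \emph{test packets}.

\emph{1. Missing a fast particle.} Let $\eta$ be a test packet focused on the plane of $R$. Assume that its focus has transverse distance at least $D^{4/5}$, and longitudinal distance at most $D^3$, from that of $R$. Then
\begin{equation}\label{miss}
A_R^+\eta\approx A_R^-\eta .
\end{equation}
Indeed, $A_R^+$ and $A_\eta^-$ lie in a common right wedge and are small, each in its rest frame, at points of its edge. By Lemma \ref{transverse}, $A_R^+A_\eta^-\Omega\approx A_\eta^-A_R^+\Omega\approx A_\eta^-A_R^-\Omega$. The last two operators are spacelike separated, which gives (\ref{miss}). The same holds for left movers.

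By Fourier transformation in $(k^-,k_\perp)$, the packet $s$ is a superposition of test packets focused on the plane of $R$. By non--stationary phase only foci within $\varepsilon\ell$ of the crossing points in (G2) contribute. Hence $A_R^+s\approx A_R^-s$.

\emph{2. Reduction to test packets.} We shall compare
\[
\xi=\hat\Theta_{\alpha\beta}\,s\qquad\text{and}\qquad\xi'=\int_R\int_LA_{R'}^{+*}A_R^-A_{L'}^{+*}A_L^-\,s .
\]
By Lemma \ref{collision}(ii) and (iv), both have spectral support within $O(\varepsilon)$ of $k$, up to negligible errors. So they are one--particle vectors. For the same reason the cutoffs in the $z$'s may be omitted in $\xi$.

By Lorentz covariance both wave functions are Gevrey at a moderate scale. By the rule above they are Gevrey at scale $D$ under boosts about $y$. Scalar products with test packets focused on the plane $x^+=y_L^+$ give their Fourier transforms in $(k^+,k_\perp)$. It therefore suffices to compare $(\eta,\xi)$ and $(\eta,\xi')$ for such test packets $\eta$, with foci at longitudinal distance at most $D^2$ and at moderate transverse distance from $y_L$.

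\emph{3. Test packets close to $y_L$.} Let the transverse distance be at most $2D^{4/5}$. Both scalar products are unchanged if all six wave functions are rotated by an angle $\phi$ about the longitudinal axis through $y_L$. Those of $\eta,s,L,L'$ are Gevrey in $\phi$ at scale $D^{4/5}$. The same is true of $R,R'$, except for a joint translation by $(e^{i\phi}-1)(y-y_L)_\perp$. This translation contributes a phase whose $\phi$--derivative has modulus at least $c\ell$ for small $\phi$, by (G3). Averaging over small $\phi$ with a Gevrey weight makes the joint wave function negligible, together with any fixed number of its derivatives. So both scalar products are negligible.

\emph{4. The other test packets.} The plane of $L'$ is within $CD^{1/2}$ of the focus of $\eta$. Expanding $\eta$ on this plane and using Step 1 gives $A_{L'}^-\eta\approx A_{L'}^+\eta$.

By Lemma \ref{basic}(iii), $s$ and $\eta$ lie in $\cC(a;D^4,C,C)$ with $a=y-(D^3,D^3)$. So $z_Rs\approx A_R^+s$ by Lemma \ref{fastlemma}(i). Move $a^-$ to within $C\tau_1/p_R$ of the plane of $R$. Then (\ref{class}) applies to $A_R^+$, and by (G1) the packet $L$ is fast for the resulting class. Hence
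\[
z_Lz_Rs\approx A_L^-A_R^+s\approx A_L^-A_R^-s\approx A_R^-A_L^-s,
\]
where the last step is locality. In the same way $z_{R'}z_{L'}\eta\approx A_{L'}^+A_{R'}^+\eta$. So $(\eta,\xi)\approx(\eta,\xi')$ will follow from
\begin{equation}\label{comm}
B\,A_L^-s\approx0,\qquad B\doteq[A_{L'}^{+*},A_R^-].
\end{equation}

Let $e$ be the intersection of the planes of $L'$ and $R$, shifted by $C\tau_1(1/p_L,1/p_R)$. Both factors in $B$ lie in $\cM(e)'$ and are small, in their rest frames, at points of its edge. By (G1) and Lemma \ref{transverse},
\[
\|B\Omega\|\le\exp(-D^{1/20}).
\]
Next, $A_L^-s\approx Y\Omega$ with $Y=A_L^-A_s(D^{3/5})\in\cM(e-(C\tau_1/p_L,0))$, and this vector has $P^-\le Cp_L$. Lemma \ref{basic}(iii), reflected and with $h=D^{1/40}$, replaces $Y$ by an operator $Y_1\in\cM(e)$ of norm at most $\exp(CD^{1/40})$. Thus $BA_L^-s\approx Y_1B\Omega\approx0$, proving (\ref{comm}). We conclude that $\xi\approx\xi'$.

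\emph{5. Summation.} Lemma \ref{fastlemma}(i) and its reflections give
\[
(A_{L'}^+\eta,A_L^-s)\approx(\eta\times^\Out L',\,s\times^\In L)
\]
for all test packets in the range of Step 2. The argument of that step then yields
\[
\int_LA_{L'}^{+*}A_L^-s\approx\int_La^\Out(L')(s\times^\In L).
\]
By (\ref{coll}), summation over $\beta$ gives $\psi_\alpha$. The same argument for $R,R'$ and summation over $\alpha$ give $\psi$.
\end{proof}

We return to the original frame and assume that all foci satisfy
\begin{equation}\label{foci}
D/2\le x^+\le2D,\qquad D/2\le x^-\le C\lambda D .
\end{equation}
Then the four factors of $\Theta=\Theta_{\alpha\beta}$ lie in $\cM(D/4,D/4)$. The two kernels have scales $1/\lambda$ and $\lambda$. By the rule above, each averaged pair has size $\Lambda^{11}$ at every $a$ with $0\le a^+\le2D$ and $0\le a^-\le C\lambda D$. In particular $\Theta$ has size $\Lambda^{11}$.

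\begin{proposition}\label{agree}
If $\Phi\in\cC(\Lambda^{12})$, then $\Theta\Phi\approx\hat\Theta\Phi$ and $\Theta^*\Phi\approx\hat\Theta^*\Phi$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{fastlemma} four times, with $\kappa=\Lambda^{13}$. The conditions (\ref{fast}) follow each time from (\ref{foci}), (G1) and the rapidities $\pm40\log\Lambda$. Let $x^-=b_R$ and $x^+=b_L$ be the planes of $R$ and $L$, and put $b=C\tau_0\Lambda^{-40}$.

First, $X_R\Phi\approx z_R\Phi$ by part (i) with $a=0$.

Secondly, let $a=(0,b_R-b)$. The operator $X_R$ lies in $\cM(a)$ and has size $(\Lambda^2,\Lambda^{40},1)$ there. By (\ref{class}), $X_R\Phi\in\cC(a;\kappa,\infty,\kappa)$. Part (i) gives $X_LX_R\Phi\approx z_Lz_R\Phi$.

Thirdly, let $a=(b_L-b,0)$. Then $X_LX_R\in\cM(a)$, and $X_L$ has size $(\Lambda^2,1,\Lambda^{40})$ there. So $\int_RX_{R'}^*X_LX_R$ and $\int_Rz_{R'}^*X_LX_R$ have size $(\Lambda^{11},\Lambda^{11},\Lambda^{40})$ at $a$. By part (ii) they agree on $\Phi$ up to a negligible error.

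Finally, part (ii) with $a=0$ replaces $X_{L'}^*$ by $z_{L'}^*$, both pairs now being averaged. The adjoint is treated by the time reflected argument.
\end{proof}

\section{Reconstruction of the wedge algebra}

Starting from $\psi=U(D,D)\psi_*$, we apply the preceding decomposition to each $\psi_{\alpha\beta}$, and so on. A branch is stopped when $\lambda$ exceeds $\Lambda^{10}$. By (G4), $\lambda$ grows geometrically after the first step, so this takes $n=O(\log D)$ steps. Each step lowers the coordinate $x^+$ of the focus by $O(\ell/\lambda)$ and raises $x^-$ by $O(\ell\lambda)$. Hence (\ref{foci}) holds throughout, with room to spare.

The final packets $s$ are given type $-$. We obtain
\begin{equation}
G=\sum c\,\Theta_1\cdots\Theta_nX_s\in\cM(D/4,D/4),\qquad\hat G=\sum c\,\hat\Theta_1\cdots\hat\Theta_nz_s,
\end{equation}
with $\sum|c|$ moderate. Proposition \ref{double} gives $\hat G\Omega\approx\psi$.

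Let $\Sigma$ be the following average of automorphisms. First restrict the momentum transfer by a Gevrey function which equals $1$ on ${\rm supp}\,\psi_*$ and is supported in a thin neighbourhood of this set. Its kernel is truncated smoothly at distance $D^{1/2}$. Then average over boosts with the kernel $D^2\check\chi(D^2t)\chi(Dt)$. For every $T$ the operator $\Sigma(T)$ has size $(D^2,1,1)$ and norm at most $C_2\|T\|$. For $T$ of moderate norm and real $b$,
\begin{equation}\label{singular}
T\Omega\approx b\psi\quad\Longrightarrow\quad\Sigma(T)\Omega\approx b\psi\ \text{ and }\ \Sigma(T)^*\psi\approx b\Omega .
\end{equation}
The last relation holds because differences of on--shell momenta are spacelike or zero. So $\Sigma(T)^*\psi$ is a multiple of $\Omega$ up to a negligible error.

\begin{lemma}\label{chain}
Let $g$ consist of a translation by at most $D^{2/3}$ and a boost of rapidity at most $D^{-1/2}$. Then $\alpha_g(\Sigma(G))$ and $\alpha_g(\Sigma(\hat G))$ agree on $\cC(\Lambda^2)$ up to negligible errors, and so do their adjoints.
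\end{lemma}

\begin{proof}
The transformed words still satisfy (\ref{foci}). The packets $s$ are fast for $(0,\Lambda^3,\Lambda^2)$, so $X_s\Phi\approx z_s\Phi$. The operators $X_s$ and $\Theta_j$ have size $\Lambda^{11}$. By (\ref{class}) all intermediate vectors lie in $\cC(\Lambda^{12})$, and Proposition \ref{agree} applies $n$ times.

For the adjoints, first replace $X_s^*$ by $z_s^*$. This is Lemma \ref{fastlemma}(ii) with $Y=\Theta_n^*\cdots\Theta_1^*$; the required sizes are provided by $\Sigma$. Then use Proposition \ref{agree} again.
\end{proof}

In particular $\Sigma(G)\Omega\approx\psi$. The norm of $\Sigma(G)$ is large, however, and we must reduce it. Choose a moderate number $N_D$ which bounds $\|\Sigma(\hat G)\|$, and which bounds $\|\Sigma(G)\|$ for every input $X\in{\cal B}(\cH)$ with $\|X\|\le C_0$. Fix an odd integer $n_0\ge\pi C_2$, and take $C_0,N_D\ge n_0$.

Let $\Pi$ be the odd polynomial with $\Pi(\sin\phi)=\sin n_0\phi$. Apply it to operators by $x^{2j+1}\mapsto T(T^*T)^j$. By polar decomposition it maps contractions to contractions. Put
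\begin{equation}\label{amplify}
G_0=\Sigma(G)/N_D,\qquad G_{j+1}=\Sigma(\Pi(G_j))/C_2,
\end{equation}
and correspondingly $b_0=1/N_D$, $b_{j+1}=\Pi(b_j)/C_2$.

The $G_j$ are contractions. By (\ref{singular}) and induction, $G_j\Omega\approx b_j\psi$ and $G_j^*\psi\approx b_j\Omega$; each step multiplies the error by a constant. As long as $b_j<1/n_0$ one has $b_{j+1}\ge2b_j$. So $b_j\ge1/n_0$ is reached after $O(\log N_D)$ steps, and for the first such $j$ we set
\[
\cT_D(X)\doteq G_j/b_j .
\]
The accumulated Poincar\'e transformations stay in the range of Lemma \ref{chain}, so $\cT_D(X)\in\cM$. Starting from $\hat G$ instead of $G$ gives an operator $\hat X_D$ of norm at most $C_0$, which depends only on the scattering data.

Call $X$ a \emph{creator of depth $D$} if
\[
X\in\cM,\quad\|X\|\le C_0,\quad X\text{ has size }(D^2,1,1),\quad\|X\Omega-U(D,D)\psi_*\|\le\exp(-D^\alpha).
\]
Here $\alpha>0$ is an absolute constant, smaller than all exponents met so far. If $C_0$ is large, translated and truncated Haag--Ruelle operators provide creators of every large depth. If $M\ge1/\alpha$, creators of depth $D^M$ satisfy (\ref{input}). We have thus shown the following.

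\begin{proposition}\label{descent}
For large $D$, the map $\cT_D$ takes the ball of radius $C_0$ in ${\cal B}(\cH)$ into itself. It takes creators of depth $D^M$ to creators of depth $D$. It is defined in terms of $U$ and the elastic amplitude alone.
\end{proposition}

Fix a large $D_0$ and put $D_{k+1}=D_k^M$. With any creator $X_{k+1}$ of depth $D_{k+1}$, let
\begin{equation}
X^{(k)}=\cT_{D_0}\circ\cdots\circ\cT_{D_k}(X_{k+1}),\qquad\hat X^{(k)}=\cT_{D_0}\circ\cdots\circ\cT_{D_{k-1}}(\hat X_{D_k}).
\end{equation}
Every $X^{(k)}$ is a creator of the same depth $D_0$.

\begin{proposition}\label{limit}
If the constant $M$ is large enough, $X^{(k)}-\hat X^{(k)}\to0$ strongly.
\end{proposition}

\begin{proof}
Let $D=D_k$. As the operators are uniformly bounded, it suffices to consider a scattering state $\Phi$ of compactly supported Gevrey wave functions with disjoint velocities. Cook's estimate gives $\Phi\approx A_1(D)\cdots A_n(D)\Omega$, with operators localized within distance $CD$ of the origin. By Lemma \ref{basic}(iii), $\Phi\in\cC(D^3)$.

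The operators $X^{(k)}$ and $\hat X^{(k)}$ are the same expression in $\Sigma(G)$ and $\Sigma(\hat G)$, respectively, taken at level $D$. This expression is built from superpositions of Poincar\'e transforms, adjoints, and products of $O(\log D)$ factors. Its nesting depth is bounded by a power of $\log D$. Telescoping each product shows that $X^{(k)}-\hat X^{(k)}$ is a superposition of terms
\begin{equation}\label{tele}
T\;\alpha_{g_1g}\big(\Sigma(G)-\Sigma(\hat G)\big)^{\#}\;Y,
\end{equation}
where $\#$ denotes the operator or its adjoint.

Here $T$ has moderate norm and $g$ is as in Lemma \ref{chain}. The transformation $g_1$ comes from the lower levels and maps $W$ into itself. The operator $Y$ is a product of transformed subexpressions of $X^{(k)}$, all in $\cM$, whose number is bounded by a power of $\log D$.

At level $j<k$, all boost factors, translations and sizes are bounded by $D_{j+1}^{100}$. At level $k$ the factors occurring in $Y$ have size $D^2$ before they are transformed by $g_1$. Since $\prod_{j<k}D_{j+1}\le D^2$, there is an absolute constant $C_3$, independent of $M$, such that (\ref{class}) gives
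\[
U(g_1)^{-1}Y\Phi\in\cC(D^{C_3}).
\]
For $M\ge C_3$, Lemma \ref{chain} shows that each term (\ref{tele}) is negligible on $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify the two Hilbert spaces by $V$. The theories then have the same $U$ and $\Omega$, and the same incoming and outgoing fields. Let $\cM_i=\cA_i(W)$ and $\cN=\cM_1\cap\cM_2$. Let $E_0$ be the projection onto $\cH_0=\overline{\cN\Omega}$.

The space $\cH_0$ is invariant under boosts and under translations into $W$. By the spectrum condition it is invariant under all translations. The boosts are the modular group of both $\cM_i$. So Takesaki's theorem \cite{Ta} provides conditional expectations of $\cM_i$ onto $\cN$, implemented by $E_0$. It suffices to show that $\cH_0=\cH$.

Carry out the construction in both theories, with common constants. The operators $\hat X^{(k)}$ are the same for both. By Proposition \ref{limit}, each of their weak limit points $X_\infty$ lies in $\cN$ and satisfies
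\[
\|X_\infty\Omega-U(D_0,D_0)\psi_*\|\le\exp(-D_0^\alpha).
\]
As $E_0$ commutes with the translations and $D_0$ is arbitrarily large, $\psi_*\in\cH_0$. The translates and boosts of the vectors $\psi_*$, for all $\rho>0$, span $\cH_1$. Thus $\cH_1\subset\cH_0$.

We pass to several particles as in wedge--local scattering theory \cite{BoBuSch,Du}. Let $\psi_1,\dots,\psi_n$ have compactly supported Gevrey wave functions with disjoint rapidity ranges, in decreasing order. Assume inductively that $\Phi=\psi_2\times^\Out\cdots\times^\Out\psi_n\in\cH_0$.

For large $\tau$ there is a point $x$ such that the truncated operators of the first theory satisfy $A=A_1(\tau)\in\cM_1(x)$ and $Y'=A_2(\tau)\cdots A_n(\tau)\in\cM_1(x)'$. Let $\tilde A\in\alpha_x(\cN)$ be the conditional expectation of $A$. Then $\tilde A\Omega=E_0A\Omega$ tends rapidly to $\psi_1$. All norms grow at most polynomially, so
\[
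\lim\tilde A\Phi=\lim Y'\tilde A\Omega=\lim AY'\Omega=\psi_1\times^\Out\Phi .
\]
The left side lies in $\cH_0$. These scattering states are total by (b), so $\cH_0=\cH$ and $\cM_1=\cN=\cM_2$. Covariance gives the assertion for every wedge.
\end{proof}

The theorem also turns selection rules of the S--matrix into symmetries of the local theory.

\begin{corollary}
Assume (a), (b), (c), and let $e^{i\varphi N}$ commute with $S$. Then $V^\In e^{i\varphi N}V^{\In\,*}$ is an internal symmetry of the dual net, and $e^{i\varphi}=\pm1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to a single net, with the wave operators $V^{\In/\Out}$ and $V^{\In/\Out}e^{i\varphi N}$. The resulting unitary preserves $\cM$ and $\Omega$. So it commutes with the antiunitary $J$, while it acts on $\cH_1$ as $e^{i\varphi}$.
\end{proof}

Thus the particle number cannot be conserved modulo any $n\ge3$. In the present setting this sharpens the theorem of Aks \cite{Ak} that scattering implies production. If the particle number is conserved modulo $2$, the dual net has a ${\mathbb Z}_2$--symmetry.

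\section{Conclusions}

For an interacting scalar particle in four dimensions, the S--matrix fixes the wedge algebras and with them all local observables. The proof exhibits generators of these algebras as weak limits of explicit expressions in the asymptotic fields. It uses the analyticity of the elastic amplitude near the forward direction, but no analytic continuation of higher amplitudes or formfactors.

The result is one of uniqueness and reconstruction. It does not say which S--matrices belong to a local theory. The operators $\hat X^{(k)}$ are defined by the scattering data alone, however, so they can be studied for a proposed S--matrix as well. One would have to show that their limits commute with those of the opposite wedge. The problem of non--trivial intersections in higher dimensions, raised in \cite{BuLe}, would then arise in concrete form.

Spin and several particle species have not been treated. They would require a version of Lemma \ref{collision} for matrix--valued amplitudes.

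\end{document}
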